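# A sharp threshold for reconstruction and rigidity of real Gaussian zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an ergodic stationary Gaussian process with $C^2$ paths. Let $\rho$ be the intensity of its zeros, and $2\pi D$ the measure of the set where its spectral density is positive. For $D>0$ we prove that the zeros determine $X$ up to sign if and only if $\rho\ge D$. If $\rho>D$, the zeros on any half-line determine all the others. If $\rho<D$ and the density is continuous almost everywhere, the zero set is not even number rigid. For such densities this answers, outside the critical case, Lachièze-Rey's question of which Gaussian zero sets are predictable or rigid.

## 1. Introduction

Throughout, $X$ is a centred stationary Gaussian process on $\mathbb R$ with $C^2$ paths and covariance $r(t)=\int e^{ixt}\mu(dx)$. The symmetric probability measure $\mu$ has no atoms; equivalently, $X$ is ergodic. Write $\mu=f\,dx+\mu_s$, with $f$ even and $\mu_s$ singular. Let $Z=Z(X)$ be the zero set. Almost surely all zeros are simple. Put
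$$
\rho=\frac1\pi\Big(\int x^2\,\mu(dx)\Big)^{1/2},\qquad D=\frac{|\{f>0\}|}{2\pi}\in[0,\infty].
$$
By Rice's formula, $\rho$ is the intensity of $Z$. The number $D$ is Landau's sampling rate [La].

Say that $Z\cap A$ *determines* $X$ if $\Psi(Z\cap A)\in\{X,-X\}$ almost surely for some measurable map $\Psi$. The zero set is:

- *completely predictable* if, for every $t$, it is almost surely a measurable function of $Z\cap(-\infty,t)$;
- *maximally rigid* if, for every bounded interval $J$, it is such a function of $Z\setminus J$;
- *number rigid* if, for every bounded interval $J$, the count $\#(Z\cap J)$ is such a function of $Z\setminus J$.

Each property implies the next.

### Results

**Theorem 1.** Suppose $\mu$ is not purely singular. Then $Z$ determines $X$ if and only if $\rho\ge D$. If $\rho>D$, then $Z\cap(-\infty,t)$ determines $X$ for every $t$.

**Theorem 2.**

(a) If $\rho>D$, then $Z$ is completely predictable.

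(b) If $\rho<D$ and $f$ is continuous almost everywhere, then $Z$ is not number rigid.

We assume neither band-limitedness nor decay of correlations. We do not decide rigidity at $\rho=D$, part (b) for arbitrary measurable $f$, or reconstruction of $X$ for purely singular $\mu$.

The main ingredient is a general position theorem. Let $PW_S$ be the space of complex $L^2$ functions with spectrum in $S$. A set is a *uniqueness set* for a function space if only the zero function vanishes on it. A random object is *equivariant* if it is a measurable function of $X$ commuting with translations. For equivariant $B\subset Z$, put $\operatorname{dens}B=\mathbb E\,\#(B\cap[0,1))$.

**Theorem 3.** Let $S\subset\operatorname{supp}\mu$ be bounded and of positive measure. An equivariant set $B\subset Z$ is almost surely a uniqueness set for $PW_S$ if and only if $\operatorname{dens}B\ge |S|/2\pi$.

### Previous work

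Lachièze-Rey [LR1] proved that $Z$ is never hyperuniform. Assaf, Buckley and Feldheim [ABF] found the order of its number variance under a mild mixing condition. The paper [LR1] also proves complete predictability when $|r(t_n)|\to1$ along some $t_n\to\infty$, a condition that forces $D=0$. It asks for a characterisation of the processes whose zeros are completely predictable or have a weaker form of rigidity.

The standard rigidity criteria [GP, GL, LR2, LR3] use linear statistics and require the structure factor to degenerate. Maximally rigid processes that are not hyperuniform also appear in [KL, Bj]. These works do not classify Gaussian zeros.

For reconstruction, the classical result is Logan's theorem [Lo]. Under a nondegeneracy condition, a bounded signal with spectrum in $a\le|x|\le b$ is determined up to a constant by its zero crossings if $b<2a$. Comparing the crossing rate with the number of degrees of freedom is an engineering heuristic. The constant in Example 1 appears in that role in [Sz, (41)], without a reconstruction theorem. Uniqueness properties of determinantal and $\mathrm{Sine}_\beta$ processes are proved in [Gh, BQS, BSZ].

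### Examples

1. Let $\mu$ be uniform on $a\le|x|\le b$, with $a>0$. Then $\pi\rho=\sqrt{(a^2+ab+b^2)/3}$ and $\pi D=b-a$. The zeros determine $X$ exactly when
$$b/a\le(7+\sqrt{33})/4=3.186\ldots$$
They are completely predictable below this ratio and not number rigid above it.

2. For $a=1$, $b=4$, the zeros do not determine $X$, but the locations of its extrema do. Indeed, $X'$ has $\pi\rho=\sqrt{341/35}>3$, and $X(t)$ lies in the closed linear span of $X'$.

3. For the covariances $\sin t/t$ and $e^{-t^2/2}$, the zeros are not number rigid.

4. Let $\mu$ have a smooth density supported in $1\le|x|\le2$. The covariance is a Schwartz function, and the zero count has linear variance and obeys a central limit theorem [Sl]. Yet the zeros are completely predictable.

### Method

Theorem 3 is modelled on the general position theorem for hyperplane sections of algebraic curves [ACGH, Ch. III]: we differentiate a linear relation among the points of the section. Ordinary dimension is replaced by von Neumann dimension, computed by mass transport as in [AL]. The Brascamp–Lieb inequality then turns linear uniqueness into reconstruction. Below the threshold, we perturb the path while keeping its zeros.

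## 2. Mean dimension

In this section equivariant objects may also depend on an independent copy $W$ of $X$, translated together with $X$. A random closed subspace $E$ is measurable if its orthogonal projection $P_E$ is strongly measurable.

For $|S|<\infty$, let $k_t$ be the reproducing kernel of $PW_S$, so that $\|k_t\|^2=|S|/2\pi$. For an equivariant closed subspace $E$ of $PW_S$ or of $\ell^2(B)$, define respectively
$$
\dim E=\mathbb E\|P_Ek_0\|^2,\qquad \dim E=\mathbb E\sum_{z\in B\cap[0,1)}\|P_E\delta_z\|^2 .
$$
Thus $\dim PW_S=|S|/2\pi$ and $\dim\ell^2(B)=\operatorname{dens}B$. This dimension is additive over orthogonal sums and continuous along monotone sequences. By stationarity, it vanishes only if $E=0$ almost surely.

**Lemma 4.** If $T:E\to E'$ is a bounded equivariant operator between such subspaces, then
$$\dim E=\dim\ker T+\dim\overline{\operatorname{ran}T}.$$

*Proof.* Let $U$ be the partial isometry in the polar decomposition of $TP_E$. It is equivariant. In either kind of ambient space, write $e_s$ for $k_s$ or $\delta_s$. Then $\|h\|^2$ is the integral of $|\langle h,e_s\rangle|^2$ against Lebesgue measure or counting measure on $B$.

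Let $m(i,j)$ be the integral of $|\langle Ue_s,e_t\rangle|^2$ over $s\in[i,i+1)$ and $t\in[j,j+1)$. Summing over the second index integrates $\|Ue_s\|^2$, and summing over the first integrates $\|U^*e_t\|^2$. Hence
$$\sum_j\mathbb E\,m(0,j)=\dim(E\ominus\ker T),\qquad \sum_j\mathbb E\,m(-j,0)=\dim\overline{\operatorname{ran}T}.$$
The sums agree term by term, by stationarity. ∎

## 3. General position

Let $S$ and $B$ be as in Theorem 3, and put $V(B)=\{h\in PW_S:h|_B=0\}$. We prove
$$
\dim V(B)=\Big(\frac{|S|}{2\pi}-\operatorname{dens}B\Big)_+, \tag{1}
$$
which implies Theorem 3.

**Step 1: reductions.** For $M\ge1$, let $B_M$ consist of the $z\in B$ with $|X'(z)|\ge1/M$ and $\sup_{|t-z|\le1}|X''(t)|\le M$. Then $B_M\uparrow B$ and $V(B_M)\downarrow V(B)$, so we may assume $B=B_M$.

Put $\delta=1/(2M^2)$. For $z\in B$ we have $|X'|\ge1/(2M)$ on $[z-\delta,z+\delta]$. In particular, $B$ is $\delta$-separated. Since $S$ is bounded, the Sobolev inequality and Plancherel's theorem give
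$$
\sum_{z\in B}\ \sup_{|t-z|\le1}|h^{(m)}(t)|^2\le C_m\|h\|^2\qquad(h\in PW_S,\ m\ge0). \tag{2}
$$
Consider the space of relations
$$\mathcal N=\Big\{c\in\ell^2(B):\sum_zc_zg(z)=0\text{ for all }g\in PW_S\Big\}.$$
It is the complex conjugate of the orthogonal complement of the range of the restriction map $PW_S\to\ell^2(B)$. Lemma 4 gives
$$\dim V(B)=|S|/2\pi-\operatorname{dens}B+\dim\mathcal N.$$
So it suffices to show that $\dim\mathcal N>0$ implies $V(B)=0$.

Assume $\dim\mathcal N>0$. Replace $B$ by the union of the supports of the elements of $\mathcal N$. This preserves $\mathcal N$ and can only enlarge $V=V(B)$. By ergodicity, the new $B$ is almost surely nonempty. We prove by induction on $m\ge1$:

> $(\mathrm H_m)$ Almost surely, every $h\in V$ vanishes to order at least $m$ at every point of $B$.

Elements of $PW_S$ are entire, so this will give $V=0$. The statement $(\mathrm H_1)$ holds by definition. Assume $(\mathrm H_m)$.

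**Step 2: moving the zeros.** Let $W$ be an independent copy of $X$. For $\theta>0$, the process $X_\theta=(X+\theta W)/\sqrt{1+\theta^2}$ has the law of $X$. Let $B^\theta$ and $V^\theta$ be $B$ and $V$ computed from $X_\theta$.

For any measurable map $F$ from $C^2(\mathbb R)$ to a separable metric space,
$$
F(X_\theta)\to F(X)\quad\text{in probability as }\theta\to0. \tag{3}
$$
Indeed, by Lusin's theorem $F$ is uniformly continuous on a compact set of probability at least $1-\varepsilon$. Both $X$ and $X_\theta$ lie in that set with probability at least $1-2\varepsilon$.

For $z\in B$, put $W_z^*=\sup_{|t-z|\le1}(|W(t)|+|W'(t)|)$. If $\theta W_z^*\le\delta/(4M)$, then $X_\theta$ is strictly monotone on $[z-\delta,z+\delta]$ and has exactly one zero $z_\theta$ there. This zero satisfies
$$
|z-z_\theta|\le2M\theta W_z^*,\qquad \frac{z-z_\theta}{\theta}\longrightarrow\frac{W(z)}{X'(z)}. \tag{4}
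$$
Call $z$ *lost* if $\theta W_z^*>\delta/(4M)$ or $z_\theta\notin B^\theta$. Let $L_\theta\subset B$ be the set of lost points.

By (3), there is a sequence $\theta\to0$ along which $B^\theta\to B$ vaguely, almost surely. Along it, each $z\in B$ is eventually not lost. Since $B$ is separated, dominated convergence gives $\operatorname{dens}L_\theta\to0$.

Put $\widetilde V^\theta=\{h\in V^\theta:h|_{L_\theta}=0\}$. By Lemma 4,
$$\mathbb E\|(P_{V^\theta}-P_{\widetilde V^\theta})k_t\|^2=\dim V^\theta-\dim\widetilde V^\theta\le\operatorname{dens}L_\theta\to0 .$$
Also $P_{V^\theta}k_t\to P_Vk_t$ in probability, by (3). The $k_t$ with $t$ rational span a dense subspace. After passing to a subsequence, we therefore have almost surely
$$
P_{\widetilde V^\theta}\to P_V\quad\text{strongly}. \tag{5}
$$

**Step 3: differentiating a relation.** By Fubini's theorem, for almost every $X$ the conclusions of Step 2, and $(\mathrm H_m)$ for each $X_\theta$ in our sequence, hold for almost every $W$. Fix such an $X$, and fix $c\in\mathcal N$ and $h\in V$. Taking the expectation over $W$ shows that
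$$
\sum_z|c_z|^2(W_z^*)^{2m}<\infty\quad\text{for almost every }W. \tag{6}
$$

Let $h_\theta=P_{\widetilde V^\theta}h$. By (5), $h_\theta\to h$ in $L^2$, so $h_\theta^{(m)}\to h^{(m)}$ uniformly. Since $c$ is a relation,
$$
\sum_zc_z\,\theta^{-m}h_\theta(z)=0. \tag{7}
$$
If $z$ is lost, then $h_\theta(z)=0$. Otherwise $h_\theta$ vanishes to order $m$ at $z_\theta$, by $(\mathrm H_m)$ for $X_\theta$. Taylor's formula and (4) give
$$
|\theta^{-m}h_\theta(z)|\le(2MW_z^*)^m\sup_{|t-z|\le1}|h_\theta^{(m)}(t)|,\qquad
\theta^{-m}h_\theta(z)\to\frac{h^{(m)}(z)}{m!}\Big(\frac{W(z)}{X'(z)}\Big)^m .
$$
By (2), (6) and the Cauchy–Schwarz inequality, the tails of (7) are small uniformly in $\theta$. Passing to the limit, for almost every $W$,
$$
\sum_zd_zW(z)^m=0,\qquad\text{where }d_z=\frac{c_zh^{(m)}(z)}{X'(z)^m}. \tag{8}
$$
The sequence $d$ is in $\ell^1(B)$ and does not depend on $W$.

**Step 4: producing a finite relation.** By Wick's formula, $\mathbb E[W(s)^mW(t)^m]=\sum_{j\le m}a_jr(s-t)^j$, with $a_j\ge0$ and $a_m=m!$. Taking the second moment of (8) yields
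$$\int\Big|\sum_zd_ze^{ixz}\Big|^2\mu^{*m}(dx)=0.$$
So the continuous function $\sum_zd_ze^{ixz}$ vanishes on $\operatorname{supp}\mu^{*m}$. For a fixed $x_0\in\operatorname{supp}\mu$, this support contains $(m-1)x_0+S$. Put
$$\psi(z)=e^{i(m-1)x_0z}\,h^{(m)}(z)/X'(z)^m .$$
Then $\sum_z\psi(z)c_ze^{ixz}=0$ on $S$, and Fourier inversion gives $\psi c\in\mathcal N$. Since $c$ was arbitrary, multiplication by $\psi$ preserves $\mathcal N$.

By (2), $\psi(z)\to0$ as $|z|\to\infty$. Suppose $\psi c\ne0$ for some $c\in\mathcal N$, and let $\lambda>0$ be the maximum of $|\psi|$ on $\operatorname{supp}c$. A subsequence of $(\psi/\lambda)^nc$ converges in $\ell^2$ to a nonzero element of $\mathcal N$ supported in the finite set $\{|\psi|=\lambda\}$. This is impossible, because a nontrivial finite exponential sum cannot vanish on a set of positive measure.

Hence $\psi c=0$ for all $c\in\mathcal N$. The supports of these $c$ cover $B$, so $h^{(m)}=0$ on $B$. This proves $(\mathrm H_{m+1})$, and with it (1) and Theorem 3. ∎

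## 4. Weighted spaces and half-lines

For an integrable $w\ge0$, let $H_w$ be the Hilbert space of functions
$$h(t)=\int_{\{w>0\}}e^{ixt}g(x)\,dx,\qquad\|h\|_w^2=\int_{\{w>0\}}\frac{|g|^2}{w}<\infty .$$
Point evaluations are bounded on $H_w$. The real elements of $H_f$ belong to the Cameron–Martin space of $X$, with the same norm.

Suppose $D_w=|\{w>0\}|/2\pi$ is finite. Dividing $g$ by $\sqrt{2\pi w}$ identifies $H_w$ unitarily with $PW_{\{w>0\}}$ and commutes with translations. We use this identification to define $\dim$ for subspaces of $H_w$.

**Lemma 5.** Suppose $w\ge f$ and $0<D\le D_w<\infty$. For equivariant $B\subset Z$,
$$\dim\{h\in H_w:h|_B=0\}\le D_w-\min(D,\operatorname{dens}B).$$
In particular, if $\rho\ge D>0$, then $Z$ is almost surely a uniqueness set for $H_f$.

*Proof.* Call the subspace $E$. Take a bounded set $S\subset\{f>0\}\cap\operatorname{supp}\mu$ of positive measure on which $w$ is bounded above and away from zero. Then $PW_S$ is a closed subspace of $H_w$ with an equivalent norm. By Lemma 4, the two norms give its subspaces the same dimensions.

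Apply Lemma 4 to the projection of $E$ into $H_w\ominus PW_S$. Its kernel is $V(B)$, so (1) gives
$$\dim E\le\Big(\frac{|S|}{2\pi}-\operatorname{dens}B\Big)_++D_w-\frac{|S|}{2\pi}.$$
Let $|S|\uparrow2\pi D$. ∎

**Proposition 6.** If $\rho>D>0$, then almost surely $Z\cap(-\infty,t)$ is a uniqueness set for $H_f$ for every $t$.

*Proof.* Fix $0<\eta<\rho-D$. Define $f_0=f$ and
$$f_{n+1}=f_n+\sum_{j\ge1}2^{-j}f_n(\cdot-\varepsilon_{n,j}),$$
where $\varepsilon_{n,j}>0$ tends to $0$ as $j\to\infty$. Translation is continuous in $L^1$, so we can choose these numbers small enough that $D_{f_n}\le D+\eta$ for all $n$.

Write $H_n=H_{f_n}$. Then $H_n\subset H_{n+1}$, and $pH_n\subset H_{n+1}$ for every finite linear combination $p$ of the functions $e^{i\varepsilon_{n,j}t}$, $j\ge1$. Such $p$ can take arbitrary values on any finite set. Otherwise a nontrivial finite sum $\sum c_ze^{i\varepsilon z}$, which is entire in $\varepsilon$, would vanish at all the $\varepsilon_{n,j}$.

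Let $U_n$ be the closure in $H_n$ of the functions that vanish on $Z\cap(-\infty,t)$ for some $t$. We must show $U_0=0$. Let $B_n$ be the set of points of $Z$ at which all of $U_n$ vanishes. These objects are equivariant and $B_{n+1}\subset B_n$. Put $\beta_n=\operatorname{dens}B_n$ and $\beta=\lim\beta_n$.

Let $z\in Z\setminus B_n$. Some $h\in H_n$ vanishes on a set $Z\cap(-\infty,t)$ and has $h(z)\ne0$. Choose $p$ as above with $p(z)=1$ and $p=0$ on the finite set $Z\cap[t,z)$. Then $ph$ is nonzero at $z$ and belongs to
$$E_z=\{g\in H_{n+1}:g=0\text{ on }Z\cap(-\infty,z)\}.$$
So there is a unique unit vector $u_z\in E_z$ with $u_z(z)>0$ that is orthogonal to $\{g\in E_z:g(z)=0\}$. For $z'>z$, the vector $u_{z'}$ lies in the latter subspace. Thus $(u_z)_{z\in Z\setminus B_n}$ is an equivariant orthonormal family in $U_{n+1}$. Lemmas 4 and 5 give
$$\rho-\beta_n\le\dim U_{n+1}\le D+\eta-\min(D,\beta_{n+1}).$$
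If $\beta\le D$, letting $n\to\infty$ gives $\rho\le D+\eta$, which is false. Hence $\beta_0\ge\beta>D$. Lemma 5 with $w=f$ and $B=B_0$ now gives $U_0=0$. ∎

## 5. From uniqueness sets to reconstruction

The path $X$ does not belong to $H_f$, so uniqueness cannot be applied to it directly. We apply it to a conditional covariance.

Write $X=Y+R$, where $Y$ and $R$ are independent continuous stationary Gaussian processes with spectral measures $f\,dx$ and $\mu_s$. Let $A$ be $\mathbb R$ or a half-line $(-\infty,t_0)$. Let $\mathcal S_A$ be the completed $\sigma$-field generated by $\operatorname{sign}X(q)$, $q\in A\cap\mathbb Q$. Since zeros are simple, $Z\cap A$ is $\mathcal S_A$-measurable. Conversely, $Z\cap A$ determines these signs up to one global flip.

**Lemma 7.** If $Z\cap A$ is almost surely a uniqueness set for $H_f$, then $X$ is measurable with respect to $\mathcal G=\mathcal S_A\vee\sigma(R)$.

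*Proof.* By the Brascamp–Lieb inequality [BL], conditioning a Gaussian vector on a convex set of positive probability does not increase the variance of any linear functional. Given $R$, finitely many signs of $X$ impose a convex condition on $Y$. By martingale convergence,
$$
\operatorname{Var}\Big(\sum a_iY(t_i)\,\Big|\,\mathcal G\Big)\le\int\Big|\sum a_ie^{ixt_i}\Big|^2f(x)\,dx. \tag{9}
$$
Take a regular conditional law of $Y$ given $\mathcal G$. Almost surely it satisfies (9) for all rational $a_i,t_i$. It then satisfies (9) for all real $a_i,t_i$, by path continuity and Fatou's lemma applied to the difference of two independent samples.

Let $K(s,t)$ be the covariance of this conditional law. By (9) and the Cauchy–Schwarz inequality,
$$\Big|\sum a_iK(s,t_i)\Big|\le K(s,s)^{1/2}\Big\|\sum a_ie^{ixt_i}\Big\|_{L^2(f\,dx)} .$$
The Riesz representation theorem gives $K(s,\cdot)\in H_f$. For $z\in Z\cap A$, the value $Y(z)=-R(z)$ is constant under the conditional law, so $K(s,z)=0$. Uniqueness forces $K\equiv0$. Thus $Y$ is $\mathcal G$-measurable. ∎

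The next lemma is needed only when $\mu_s\neq0$.

**Lemma 8.** If $D>0$, then $R$ is $\mathcal S_A$-measurable. If $D=0$, then $\operatorname{sign}X(t)$ is $\mathcal S_A$-measurable for every $t$.

*Proof.* We use the following standard facts about the Pinsker $\sigma$-field $\Pi$, the largest factor of zero entropy [Gl, Ch. 18].

- It is trivial for a factor of an i.i.d. sequence.
- For a product system, it is the product of the two Pinsker fields.
- It contains the remote past of every finite-valued stationary process in the system.
- Conditioning on it does not change the entropy of a finite block of such a process given its past.

Fix $t$ and consider the system $(Y(t+n),R(t+n))_{n\in\mathbb Z}$. Its first component has absolutely continuous spectrum, so it is a moving average of i.i.d. Gaussians. Its second component is Gaussian with singular spectrum, so it has zero entropy [dlR]. Hence $\Pi=\sigma(R(t+n):n\in\mathbb Z)$.

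Put $s_n=\operatorname{sign}X(t+n)$, $\mathcal T_m=\sigma(s_n:n\le-m)$ and $\mathcal T=\bigcap_m\mathcal T_m\subset\Pi$. By the last fact, $s_0$ is conditionally independent of $\Pi$ given $\mathcal T_m$. Therefore
$$\mathbb E[s_0\mid\Pi]=\mathbb E\big[\mathbb E[s_0\mid\mathcal T_m]\,\big|\,\Pi\big]\longrightarrow\mathbb E[s_0\mid\mathcal T].$$
The right side is $\mathcal S_A$-measurable. If $D=0$, the left side is $s_0$. If $D>0$, it is $2\Phi(R(t)/\sigma)-1$, where $\sigma^2=\int f$ and $\Phi$ is the standard normal distribution function. This is an injective function of $R(t)$. ∎

**Proof of the positive parts of Theorems 1 and 2.** Suppose that $\rho\ge D>0$ and $A=\mathbb R$, or that $\rho>D>0$ and $A$ is a half-line. Lemma 5, Proposition 6 and Lemmas 7 and 8 show that $X=\Psi(\operatorname{sign}X|_A)$ almost surely, for some measurable $\Psi$. Since $-X$ has the same law as $X$, also $-X=\Psi(-\operatorname{sign}X|_A)$. Applying $\Psi$ to either sign pattern compatible with $Z\cap A$ therefore gives $\pm X$.

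If $D=0$, Lemma 8 shows that $Z$ is a function of the signs on any half-line $A$. The same symmetry argument shows that it is a function of $Z\cap A$. ∎

## 6. Moving the path while keeping its zeros

Write $I_j=[j,j+1]$ and $|h|_j=\sup_{I_j}(|h|+|h'|)$. For a $C^2$ path $x$, define
$$
M_j=1+\sup_{I_j}(|x'|+|x''|),\qquad
a_j=\min\Big\{1,\ |x(j)|,\ |x(j+1)|,\ \min_{I_j}\max(|x|,|x'|)\Big\},
$$
and $\kappa_j=\kappa_j(x)=a_j^2/(8M_j)$.

**Lemma 9.** We have $\mathbb P(\kappa_j(X)<\varepsilon)\le C\varepsilon^{1/16}$. Suppose that $\kappa_j(x)>0$, that $h\in C^1$ vanishes on $Z(x)\cap I_j$, and that $|h|_j\le\kappa_j$. Then $x\pm h$ have the same zeros in $I_j$ as $x$, and at each of them
$$|h'(z)/x'(z)|\le|h|_j/(2\kappa_j)\le1/2 .$$

*Proof.* By Fernique's theorem, $\mathbb EM_j<\infty$. Suppose $M_j\le\varepsilon^{-1/4}$ and $\max(|X|,|X'|)<\varepsilon$ somewhere in $I_j$. Then $\max(|X|,|X'|)\le2\varepsilon$ at some point of a grid of mesh $\varepsilon^{5/4}$. At each grid point this has probability $O(\varepsilon^2)$. Hence $\mathbb P(a_j<\varepsilon)\le C\varepsilon^{1/4}$. The first claim follows, because $\kappa_j<\varepsilon$ forces $a_j<\varepsilon^{1/4}$ or $8M_j>\varepsilon^{-1/2}$.

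Let $\Delta(t)=\min(1,\operatorname{dist}(t,Z(x)\cap I_j))$. We claim that $|x(t)|\ge2\kappa_j\Delta(t)$ on $I_j$. Only the case $|x(t)|<2\kappa_j$ needs proof. In that case $|x'(t)|\ge a_j$, so $|x'|\ge a_j/2$ at all points of $I_j$ within $a_j/(2M_j)$ of $t$.

Move from $t$ in the direction in which $|x|$ decreases. We meet a zero within distance $2|x(t)|/a_j<a_j/(2M_j)$, and we do so before reaching an endpoint, where $|x|\ge a_j$. Thus $|x(t)|\ge a_j\Delta(t)/2$, proving the claim.

Since $|h(t)|\le|h|_j\Delta(t)$, we get $|h|\le|x|\cdot|h|_j/(2\kappa_j)$ on $I_j$. The remaining assertions follow. ∎

Now let $A$ be a finite union of intervals $I_j$. Say that $h$ is *small for $x$* if $\kappa_j(x)>0$ and $|h|_j\le\kappa_j(x)$ for every $I_j\subset A$.

**Lemma 10.** The conditional laws $\nu_{\mathbf z}$ of $X$ given $Z\cap A=\mathbf z$ can be chosen so that the following holds for almost every $\mathbf z$. For all real $h\in H_f$ vanishing on $\mathbf z$, and all Borel sets $E$ of paths,
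$$
\nu_{\mathbf z}(E)\ge e^{-\|h\|_f^2/2}\int\mathbf 1\{h\text{ small for }x,\ x+h\in E,\ x-h\in E\}\prod_{z\in\mathbf z}\Big(1-\Big|\frac{h'(z)}{x'(z)}\Big|\Big)\,\nu_{\mathbf z}(dx).
$$

*Proof.* Since $\mu$ has no atoms, the values of $X$ at distinct points $\mathbf z=(z_1,\dots,z_n)$ have a joint density $p_{\mathbf z}$. Let $\gamma_{\mathbf z}$ be the Gaussian law of $X$ conditioned to vanish at these points. The weighted Kac–Rice formula [AW, Theorem 6.4], applied to $\mathbf z\mapsto(X(z_1),\dots,X(z_n))$, says that
$$
\mathbb E\sum_{\substack{z_1<\dots<z_n\\ z_i\in Z\cap A}}F(X,\mathbf z)=\int_{\substack{z_1<\dots<z_n\\ z_i\in A}}p_{\mathbf z}(0)\int F(x,\mathbf z)\prod_i|x'(z_i)|\,\gamma_{\mathbf z}(dx)\,d\mathbf z .
$$
This is an identity between measures in $(x,\mathbf z)$, so it extends from continuous weights to all Borel $F\ge0$. Inserting the factor $\mathbf 1\{Z(x)\cap A=\mathbf z\}$ shows that $\nu_{\mathbf z}$ is proportional to $w_{\mathbf z}\gamma_{\mathbf z}$, where
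$$w_{\mathbf z}(x)=\mathbf 1\{Z(x)\cap A=\mathbf z\}\prod_{z\in\mathbf z}|x'(z)| .$$

The function $h$ lies in the Cameron–Martin space of $\gamma_{\mathbf z}$, with norm $\|h\|_f$. Let $\xi$ be the associated Gaussian linear functional. For $F\ge0$, the Cameron–Martin formula and $\cosh\xi\ge1$ give
$$
\int F\,d\gamma_{\mathbf z}=e^{-\|h\|_f^2/2}\int\frac{F(x+h)e^{-\xi}+F(x-h)e^{\xi}}2\,d\gamma_{\mathbf z}\ \ge\ e^{-\|h\|_f^2/2}\int\min_\pm F(x\pm h)\,d\gamma_{\mathbf z}.
$$
Take $F=\mathbf 1_Ew_{\mathbf z}$ and use Lemma 9. ∎

## 7. No reconstruction when $\rho<D$

**Proposition 11.** If $\rho<D$, there is $\delta>0$ such that, for all large integers $T$ and every $L^2[0,T]$-valued measurable function $\psi$ of $Z\cap[0,T]$,
$$\mathbb P\Big(\min_\pm\|X\pm\psi\|_{L^2[0,T]}\le\delta\sqrt T\Big)\le\frac34 .$$

*Proof.* Choose $b\ge1$, $\alpha>0$ and a symmetric set $S\subset[-b,b]$ such that $f$ is bounded away from zero on $S$ and $|S|/2\pi>\rho+3\alpha$. The constants below do not depend on $T$, $\delta$, $\psi$ or the zeros.

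*Many directions preserve the zeros.* We use Landau's eigenvalue argument [La]. The compression to $PW_S$ of multiplication by $\mathbf 1_{[0,T]}$ has eigenvalues $\lambda_i\in[0,1]$, with
$$\sum\lambda_i=\frac{T|S|}{2\pi},\qquad\sum\lambda_i^2=\int_0^T\!\!\int_0^T|k_0(s-t)|^2\,ds\,dt=\frac{T|S|}{2\pi}+o(T).$$
Thus $\sum\lambda_i(1-\lambda_i)=o(T)$, and for large $T$ at least $(\rho+3\alpha)T$ eigenvalues exceed $1/2$. Their eigenfunctions can be chosen real. On their span, $\|h\|_f\le C\|h\|_{L^2[0,T]}$.

Take $A=[0,T]$ and fix a configuration $\mathbf z$ with at most $(\rho+\alpha)T$ points. The span above contains a real subspace of ordinary dimension $d=\lceil\alpha T\rceil$ whose elements vanish on $\mathbf z$. Let $G$ be a standard Gaussian vector in this subspace for the norm $\|\cdot\|_f$.

An $L^2[0,T]$-ball of radius $\delta\sqrt T$ meets the subspace in a set of $\|\cdot\|_f$-diameter at most $C\delta\sqrt T$. The volume formula for Euclidean balls gives
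$$
\sup_y\mathbb P\big(\|G-y\|_{L^2[0,T]}\le\delta\sqrt T\big)\le(C\delta)^d. \tag{10}
$$

*Small perturbations have at least exponential probability.* By the Cauchy–Schwarz inequality, $\operatorname{Var}G^{(l)}(j)\le b^{2l}$. Fix a path $x$ with all $\kappa_j>0$, and put $\varepsilon_j=\kappa_je^{-2b}/(1+2b)$. By Taylor expansion, $G$ is small for $x$ if $|G^{(l)}(j)|\le\varepsilon_j(2b)^l$ for all $l\ge0$ and $0\le j<T$.

Šidák's inequality [Si] says that, for a centred Gaussian vector, the probability of an intersection of symmetric slabs is at least the product of their probabilities. With $\zeta$ a standard normal variable, it gives
$$\mathbb P(G\text{ small for }x)\ge\prod_{j=0}^{T-1}\prod_{l\ge0}\mathbb P(|\zeta|\le2^l\varepsilon_j)\ge\exp\Big(-C\sum_{j=0}^{T-1}\log^2\kappa_j\Big).$$
Consequently,
$$
\mathbb E\big[e^{-\|G\|_f^2/2}\mathbf 1\{G\text{ small for }x\}\big]=2^{-d/2}\,\mathbb P(G/\sqrt2\text{ small for }x)\ge2^{-d/2}e^{-C\sum_j\log^2\kappa_j}. \tag{11}
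$$

*Comparison.* By Lemma 9 and Markov's inequality, there is $C_1$ such that the event $\Omega_T=\{\sum_{j=0}^{T-1}\log^2\kappa_j\le C_1T\}$ has probability at least $3/4$. Put
$$Q=\Big\{x:\min_\pm\|x\pm\psi(\mathbf z)\|_{L^2[0,T]}\le\delta\sqrt T\Big\},\qquad E_h=(Q+h)\cup(Q-h).$$
If $x\in Q$, then $x\pm h\in E_h$. Apply Lemma 10 with $h=G$ and $E=E_G$, and average over $G$. The product in that lemma is at least $2^{-\#\mathbf z}$. By (10) and (11),
$$4(C\delta)^d\ge\mathbb E\,\nu_{\mathbf z}(E_G)\ge e^{-C_2T}\,\nu_{\mathbf z}(Q\cap\Omega_T).$$
Since $d\ge\alpha T$, a small enough $\delta$ gives $\nu_{\mathbf z}(Q\cap\Omega_T)\le1/4$.

Finally, by the ergodic theorem, $\#(Z\cap[0,T])>(\rho+\alpha)T$ has probability at most $1/4$ for large $T$. Adding the three bounds of $1/4$ proves the proposition. ∎

**End of the proof of Theorem 1.** Suppose $Z$ determines $X$. Then $|X(0)|$ is a function of $Z$, so $\mathbb E[\,|X(0)|\mid Z\cap[-l,l]\,]\to|X(0)|$ in $L^2$ as $l\to\infty$. Put $u_T(t)=\mathbb E[\,|X(t)|\mid Z\cap[0,T]\,]$. By stationarity,
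$$\mathbb E\int_0^T(|X|-u_T)^2\,dt=o(T).$$
Let $\psi$ be $u_T$ multiplied by the sign that starts at $+1$ and flips at each zero. Then $\mathbb E\min_\pm\|X\pm\psi\|^2_{L^2[0,T]}=o(T)$. By Proposition 11, this is impossible when $\rho<D$. ∎

## 8. No number rigidity when $\rho<D$

We prove Theorem 2(b). Since $f$ is continuous almost everywhere, almost every point of $\{f>0\}$ has a neighbourhood on which $f$ is bounded away from zero. So there are a symmetric compact set $S$ and $\varepsilon>0$ such that $|S|>2\pi\rho$ and $f$ is bounded away from zero on $S'=S+[-\varepsilon,\varepsilon]$.

Put $N_j=\#(Z\cap I_j)$. By Lemma 9, the finiteness of $\mathbb EN_j$ and the Borel–Cantelli lemma, there is a constant $p$ such that
$$
\sum_j\frac{1+N_j}{(1+|j|)^p\,\kappa_j}<\infty\quad\text{almost surely}. \tag{12}
$$
Let $\mathcal K$ be the separable Hilbert space of real functions $v$ with spectrum in $S'$ and $\|v\|_{\mathcal K}^2=\int(1+t^2)^pv(t)^2\,dt<\infty$. We have
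$$
\|v\|_f\le C\|v\|_{\mathcal K},\qquad|v|_j\le C(1+|j|)^{-p}\|v\|_{\mathcal K}. \tag{13}
$$
The second bound follows by writing $v=v*\chi$, where $\chi$ is a fixed Schwartz function whose Fourier transform equals $1$ on $S'$.

**Step 1: a perturbation that adds zeros.** By (1) and ergodicity, almost surely some nonzero function in $PW_S$ vanishes on $Z$. Since $S$ is symmetric, we may take it real. Multiply it by a nonzero real Schwartz function with spectrum in $[-\varepsilon,\varepsilon]$, and if necessary by a linear factor. This gives $h\in\mathcal K$, vanishing on $Z$, such that $h/X$ takes both signs.

Rescale $h$ so that $h/X$ takes values above $1$ and below $-1$, and so that $h'(z)\ne\pm X'(z)$ for every $z\in Z$. The last requirement excludes only countably many scalars.

Each of the functions $1\pm h/X$ extends continuously to $\mathbb R$, is nonzero on $Z$, and takes both signs. Each therefore takes both signs within a single component of $\mathbb R\setminus Z$. Thus $X\pm h$ both change sign at every point of $Z$ and also away from $Z$.

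Almost surely $Z$ contains no integer. It follows that for every large integer $L$, all continuous functions sufficiently close to $X+h$ or $X-h$, uniformly on $J=[-L,L]$, have more zeros in $J$ than $X$ has.

**Step 2: making it depend only on exterior zeros.** For integers $n>L$, put $A_n=\{t:L\le|t|\le n\}$. For $v\in\mathcal K$, let $h_n$ be the orthogonal projection of $v$ onto $\{g\in\mathcal K:g|_{Z\cap A_n}=0\}$. For fixed $L$ and $v$, it is a measurable function of $Z\cap A_n$. Moreover,
$$\|h_n\|_{\mathcal K}\le\|v\|_{\mathcal K},\qquad\|h_n-h\|_{\mathcal K}\le\|v-h\|_{\mathcal K}.$$
Let $\Gamma(L,v)$ be the event that, for all $n>L$:

1. both $X+h_n$ and $X-h_n$ have more zeros in $J$ than $X$ has;
2. $\sum_{j:\,I_j\not\subset J}(1+N_j)\,|h_n|_j/\kappa_j\le1$.

By Step 1, (12) and (13), these conditions hold if we first take $L$ large and then take $v$ close to $h$. We can take $v$ from a fixed countable dense subset of $\mathcal K$. Hence there are deterministic $L$ and $v$ for which $\Gamma=\Gamma(L,v)$ has positive probability.

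**Step 3: contradiction.** Suppose $\#(Z\cap J)$ is a function of $Z\setminus J$. By martingale convergence, there are integer-valued measurable functions $\phi_n$ such that the error sets
$$E_n=\{x:\#(Z(x)\cap J)\ne\phi_n(Z(x)\cap A_n)\}$$
satisfy $\mathbb P(X\in E_n)\to0$.

On $\Gamma$, condition 2 makes $h_n$ small for $X$ on $A_n$. By Lemma 9, the paths $X\pm h_n$ have the same zeros in $A_n$ as $X$, and
$$\prod_{z\in Z\cap A_n}\Big(1-\Big|\frac{h_n'(z)}{X'(z)}\Big|\Big)\ge1-\sum_{j:\,I_j\not\subset J}\frac{N_j|h_n|_j}{2\kappa_j}\ge\frac12 .$$
If in addition $X\notin E_n$, condition 1 shows that both $X\pm h_n$ lie in $E_n$.

Apply Lemma 10 with $A=A_n$, $h=h_n$ and $E=E_n$, and integrate over $Z\cap A_n$. Using (13), we obtain
$$\mathbb P(X\in E_n)\ge\tfrac12e^{-C^2\|v\|_{\mathcal K}^2/2}\big(\mathbb P(\Gamma)-\mathbb P(X\in E_n)\big).$$
This contradicts $\mathbb P(X\in E_n)\to0$. So $Z$ is not number rigid. ∎
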